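# DIFFUSIVE TRANSPORT AT THE QUANTUM HALL TRANSITION: A FREDHOLM INDEX APPROACH

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that transport across a quantum Hall plateau transition is at least diffusive. For the random Landau Hamiltonian, and for Anderson perturbations of lattice Chern insulators, the $p$-th moment of the position over a time $\tau$ is at least $\tau^{p/2-1}$, up to a power of $\log\tau$. This raises the transport exponent $1/4$ of Germinet, Klein and Schenker to the predicted value $1/2$. The proof localizes the Fredholm index of a Toeplitz operator whose symbol is built from two switch functions.

## 1. Introduction

A planar electron in a constant magnetic field and a random potential is governed by the operator

$$H=H_b+\sum_{i\in\mathbf Z^2}\omega_i\,u(\cdot-i),\qquad H_b=\Big(\frac1i\frac{\partial}{\partial x_1}+\frac b2x_2\Big)^2+\Big(\frac1i\frac{\partial}{\partial x_2}-\frac b2x_1\Big)^2,$$

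on $L^2(\mathbf R^2)$. Here $b>0$, $u\ge0$ is a bump function, and the $\omega_i$ are independent and identically distributed. The potential broadens each Landau level into a band. The Hall conductance is constant on intervals of localized states, and it changes as the Fermi energy crosses a band. So each band must contain states that are not localized, as Halperin argued in [10]. The question we address is how fast these states move.

Let $\chi_x$ be the indicator of the unit square at $x\in\mathbf Z^2$, and let $\mathcal X$ be a smooth energy cutoff. The usual measure of spreading is

$$M_p(\tau)=\frac1\tau\int_0^\infty e^{-t/\tau}\;\mathbf E\sum_{x\in\mathbf Z^2}|x|^p\,\|\chi_xe^{-itH}\mathcal X(H)\chi_0\|_2^2\,dt, \tag{1.1}$$

where $\|\cdot\|_2$ is the Hilbert–Schmidt norm. The *transport exponent* is the limit, as $p\to\infty$, of $\liminf_{\tau\to\infty}\log M_p(\tau)/(p\log\tau)$. It is $0$ for localized motion, $1/2$ for diffusion and $1$ for ballistic motion. The scaling theory of the plateau transition predicts the value $1/2$. See [3,11].

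Bellissard, van Elst and Schulz-Baldes [2] showed that a localization length, defined through the second moment, cannot remain finite between two plateaux. Their argument gives no rate. A rate was obtained by Germinet, Klein and Schenker [8], who combined the jump of the Hall conductance with the converse to the multiscale analysis in [6]. They found an energy in each band such that

$$M_p(\tau)\ge c\,\tau^{p/4-6},\qquad p>24, \tag{1.2}$$

whenever $\mathcal X=1$ near that energy. Their delocalization theorem was later extended to overlapping bands [9], and by Panati, Rojas-Molina and Rossi to lattice Chern insulators [14]. To our knowledge, the exponent $1/4$ in (1.2) has not been improved.

In this paper we reach the diffusive exponent. Let $E_-<E_+$ be two energies, in gaps or in the localized region, at which the Hall conductances differ. Let $\mathcal X=1$ near $[E_-,E_+]$. We will show in Theorem 6.2 that for all large $\tau$, the wave packet in (1.1) has weight at least $c/\tau$ beyond the distance $c\,\tau^{1/2}(\log\tau)^{-3}$. Consequently

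$$M_p(\tau)\ge c_p\,\frac{\tau^{p/2-1}}{(\log\tau)^{3p}}. \tag{1.3}$$

Thus the transport exponent is at least $1/2$, and every moment of order $p>2$ grows like a positive power of $\tau$. For lattice models we prove (1.3) with $(\log\tau)^p$ in the denominator. We also obtain a rate for the mean square displacement in these models:

$$M_2(\tau)\ge c\log\tau. \tag{1.4}$$

Thiang and Xia [17] identified the Hall conductance with the Fredholm index of the Toeplitz operator with symbol $f_1+if_2$, where $f_1,f_2$ are switch functions in the two coordinate directions. The essential spectrum of this operator lies on the boundary of a square, and the index inside the square does not depend on the switch functions. We write our symbol in a form modelled on theirs. We make the switches much wider than the distance that the electron travels in time $\tau$. We also move the point where they cross.

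If transport is slow, the index can then be computed near the crossing point, with a Fermi function of width $1/\tau$ in place of the Fermi projection. This *local index* is defined as long as the crossing point avoids the states whose energy is within $1/\tau$ of the Fermi energy. In a box of side $c\,\tau^{1/2}$ there are very few such states. So we can steer the crossing point around them while raising the Fermi energy from $E_-$ to $E_+$. The local index cannot change along the way, which contradicts the jump of the Hall conductance. The comparison of $1/\tau$ with the level spacing is Thouless's criterion [18], and it is the source of the exponent $1/2$. No multiscale analysis enters the argument.

Two limitations should be mentioned. We prove lower bounds only. Also, (1.2) holds at all times for cutoffs near a single energy, whereas (1.3) uses a cutoff that covers $[E_-,E_+]$. In Section 7 we obtain the exponent $1/2$ at a single energy along a sequence of times, and at all times if the critical energy is isolated.

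## 2. Random Hamiltonians and insulating energies

We write $|x|=\max\{|x_1|,|x_2|\}$. We treat two models together. In both,

$$H=H_0+\sum_{i\in\mathcal I}\omega_iu_i,$$

where the $\omega_i$ are independent and identically distributed, with a bounded density supported in $[-M,M]$. Each index $i$ has a position $x(i)\in\mathbf Z^2$.

*The Landau model.* The Hilbert space is $\mathcal H=L^2(\mathbf R^2)$, and $\chi_x$ is multiplication by the indicator of $x+[0,1)^2$. We have $H_0=H_b$, $\mathcal I=\mathbf Z^2$, $x(i)=i$ and $u_i=u(\cdot-i)$. The function $u\ge0$ is bounded, measurable, compactly supported, and bounded away from zero on some disc.

*The lattice model.* Here $\mathcal H=\ell^2(\mathbf Z^2;\mathbf C^d)$, and $\chi_x$ is the projection onto the site $x$. The self-adjoint operator $H_0$ commutes with the ordinary or magnetic translations and satisfies $\|\chi_xH_0\chi_y\|\le Ce^{-c|x-y|}$. The $u_i$ are the projections onto the standard basis vectors, and $x(i)$ is the site of $u_i$.

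A bounded function $\zeta$ on $\mathbf Z^2$ is identified with the operator $\sum_x\zeta(x)\chi_x$. Constants $C,c>0$ may change from line to line. They never depend on $\omega$, on the time scale $\tau$, or on the lengths $\ell,L,R$ below.

We need three standard facts. First, for a bounded Borel function $f$, the expectation $\mathbf E\|\chi_xf(H)\chi_y\|_2^2$ depends only on $x-y$. Second, if $\psi$ is smooth and vanishes near $+\infty$, then for every $k$,

$$\|\chi_x\psi(H)\chi_y\|\le C_k(1+|x-y|)^{-k}. \tag{2.1}$$

This follows from the Combes–Thomas estimate; see [5]. Third,

$$\|e^{-tH}\chi_x\|_2\le Ct^{-1/2},\qquad 0<t\le1, \tag{2.2}$$

by the diamagnetic inequality in the Landau model, and trivially on the lattice. Hence $f(H)\chi_x$ is Hilbert–Schmidt, uniformly in $x$ and $\omega$, whenever $f$ is bounded and vanishes near $+\infty$.

**Definition 2.1.** Let $P_E=\chi_{(-\infty,E]}(H)$. The energy $E$ is *insulating* if for every $k$,

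$$\mathbf E\|\chi_xP_E\chi_0\|_2^2\le C_k(1+|x|)^{-k},\qquad x\in\mathbf Z^2.$$

An energy in a gap of the almost sure spectrum is insulating, by (2.1) and (2.2). So is every energy in the region of complete localization [7, Theorem 3].

A *cutoff* is a function $\mathcal X\in C_c^\infty(\mathbf R)$ with $0\le\mathcal X\le1$. Given a cutoff, write

$$V_t=e^{-itH}\mathcal X(H),\qquad \mathrm{Av}_\tau\,h=\frac1\tau\int_0^\infty e^{-t/\tau}h(t)\,dt,$$

and

$$\Pi(R,\tau)=\mathrm{Av}_\tau\,\mathbf E\sum_{|x|\ge R}\|\chi_xV_t\chi_0\|_2^2 .$$

With $M_p$ defined by (1.1) in both models, we have

$$M_p(\tau)=\int_0^\infty pR^{p-1}\,\Pi(R,\tau)\,dR. \tag{2.3}$$

Until the end of Section 6, we fix insulating energies $E_-<E_+$ and a cutoff $\mathcal X$ that equals $1$ on an open interval $J\supset[E_-,E_+]$. The parameter $\tau$ is assumed to be large.

## 3. Commutators with slowly varying functions

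The purpose of this section is to show that slow transport makes smoothed Fermi projections almost commute with slowly varying functions. The estimate will hold for all Fermi energies at once.

**Lemma 3.1.** *Let $\|V\|\le1$, let $\zeta:\mathbf Z^2\to[-1,1]$, and let $0<\delta<1$. Then $[V,\zeta]=X+Y$, where*

$$\|X\|\le4\delta,\qquad \|Y\|_2^2\le9\sum_{|\zeta(x)-\zeta(y)|>\delta}\|\chi_xV\chi_y\|_2^2 .$$

*Proof.* Put $\zeta'=\delta\lfloor\zeta/\delta\rfloor$, so that $\|[V,\zeta-\zeta']\|\le2\delta$. Let $Z_j$ be the projection onto the set where $\zeta'=j\delta$. Then

$$[V,\zeta']=\sum_{j,j'}\delta(j'-j)\,Z_jVZ_{j'}.$$

The terms with $j'-j=1$ have orthogonal initial spaces and orthogonal ranges, so their sum has norm at most $\delta$. The same holds for $j'-j=-1$. Let $Y$ be the sum of the remaining terms. It involves only pairs $x,y$ with $|\zeta(x)-\zeta(y)|>\delta$, and its coefficients are at most $3$ in absolute value. $\square$

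Let $\mathcal Z(L,\ell)$ be the set of functions $\zeta:\mathbf Z^2\to[-1,1]$ that vanish for $|x|>L$ and satisfy $|\zeta(x)-\zeta(y)|\le3|x-y|/\ell$. Define

$$\Delta_{L,R}(V)=\sum_{|x|\le L}\ \sum_{|y-x|\ge R}\big(\|\chi_xV\chi_y\|_2^2+\|\chi_yV\chi_x\|_2^2\big).$$

For $\|V\|\le1$ and $\zeta\in\mathcal Z(L,\ell)$, Lemma 3.1 gives

$$\|[V,\zeta]\|\le4\delta+3\,\Delta_{L,R}(V)^{1/2},\qquad R=\delta\ell/3. \tag{3.1}$$

By translation invariance, for $L\ge1$,

$$\mathbf E\,\mathrm{Av}_\tau\Delta_{L,R}(V_t)\le18L^2\,\Pi(R,\tau). \tag{3.2}$$

Fix a smooth function $G:\mathbf R\to[0,1]$ with $G=1$ on $(-\infty,-1]$ and $G=0$ on $[1,\infty)$. The smoothed Fermi projection is

$$A_E=G(\tau(H-E)).$$

**Proposition 3.2.** *There is a constant $C_1$ such that for all $E\in[E_-,E_+]$ and $\zeta\in\mathcal Z(L,\ell)$,*

$$\|[A_E,\zeta]\|\le C_1\big(\mathrm{Av}_\tau\|[V_t,\zeta]\|+\ell^{-1}\big).$$

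*Proof.* Choose a smooth $g:\mathbf R\to[0,1]$ that equals $1$ to the left of $J$ and vanishes on a neighborhood of $[E_-,\infty)$. Put $w(\lambda)=G(\tau(\lambda-E))-g(\lambda)$. For large $\tau$ we have $|w|\le1$ and $w\mathcal X=w$. In this proof $g$, $w$ and $\mathcal X$ also denote the corresponding functions of $H$, so that $A_E=g+w$. By (2.1) and the Schur test,

$$\|[g,\zeta]\|+\|[\mathcal X,\zeta]\|\le C/\ell. \tag{3.3}$$

Let $Y=\mathcal X\zeta\mathcal X$. Since $w\zeta-wY=w[\mathcal X,\zeta]$, and likewise for the adjoint,

$$\|[w,\zeta]\|\le\|[w,Y]\|+C/\ell. \tag{3.4}$$

Put $Y(t)=e^{itH}Ye^{-itH}$ and $Y_\tau=\mathrm{Av}_\tau Y(t)$. From the identity

$$Y(t)-Y=V_t^*[\zeta,V_t]+\mathcal X[\mathcal X,\zeta]$$

we obtain

$$\|Y_\tau-Y\|\le\mathrm{Av}_\tau\|[V_t,\zeta]\|+C/\ell. \tag{3.5}$$

Integration by parts gives $i[H,Y_\tau]=(Y_\tau-Y)/\tau$. There is no domain issue, because $Y$ acts in a bounded spectral subspace of $H$.

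Write $w(\lambda)=\int\hat w(s)e^{is\lambda}ds$. The function $w'$ is a rescaled translate of $G'$ minus the fixed function $g'$. Hence $\int|s\hat w(s)|\,ds\le C\tau$, and

$$\|[w,Y_\tau]\|\le C\tau\|[H,Y_\tau]\|=C\|Y_\tau-Y\|.$$

Thus $\|[w,Y]\|\le(C+2)\|Y_\tau-Y\|$. Combining this with (3.3)–(3.5) completes the proof. $\square$

## 4. Fredholm index and local index

For $a\in\mathbf R^2$ and $\ell\ge1$, define the switch functions

$$f_j(x)=\frac{x_j-a_j}{\max\{\ell,|x-a|\}},\quad j=1,2,\qquad\text{and}\qquad F=F_{a,\ell}=f_1+if_2 .$$

The values of $F$ lie in the square $S=\{s+it:s,t\in[-1,1]\}$, and they lie on $\partial S$ when $|x-a|\ge\ell$. Unlike the switch functions in [17], ours become wider far from the crossing point $a$:

$$|f_j(x)-f_j(y)|\le\frac{2|x-y|}{\max\{\ell,|x-a|\}}. \tag{4.1}$$

This allows us to treat mobility gaps together with spectral gaps.

**Lemma 4.1.** *Let $E$ be insulating and put $P=P_E$.*

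(1) *For $0<\delta<1$ and every $k$, the probability that $\|[P,f_j]\|>7\delta$ is at most $C_{\delta,k}\,\ell^{-k}$.*

(2) *Almost surely, the essential spectrum of the Toeplitz operator $T_F=PFP$ on $P\mathcal H$ is contained in $\partial S$. Its index $n(E)$ is independent of $a$ and $\ell$, and is almost surely constant.*

*Proof.* By (4.1) and Definition 2.1,

$$\mathbf E\sum_{|f_j(x)-f_j(y)|>\delta}\|\chi_xP\chi_y\|_2^2\le C_{\delta,k}\sum_x\max\{\ell,|x-a|\}^{-k-2}\le C_{\delta,k}\,\ell^{-k}.$$

Now (1) follows from Lemma 3.1 and Markov's inequality.

The sum is almost surely finite for every $\delta$, so Lemma 3.1 also shows that $[P,f_j]$ is almost surely compact. Hence $h\mapsto P(h\circ F)P$ is a $*$-homomorphism from $C(S)$ to the Calkin algebra of $P\mathcal H$. Since each $\chi_xP$ is compact, this homomorphism annihilates the functions that vanish on $\partial S$. This proves the assertion about the essential spectrum.

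A change of $a$ or $\ell$ alters $F$ by a function that vanishes at infinity, and so it alters $T_F$ by a compact operator. In particular the index is invariant under translations of $\omega$. By ergodicity it is almost surely constant. $\square$

**Remark.** Outside a bounded set, the segment from $F(x)$ to $e^{i\arg x}$ stays away from $0$. So $n(E)$ is also the index of $Pe^{i\arg x}P$, which is $2\pi$ times the Hall conductance [1,2], with the sign convention of [17].

In the Landau model, suppose that $M\|\sum_iu_i\|<b$. Then the energies $2jb$, $j\ge0$, lie in gaps. The projection $P_{2jb}$ varies continuously in norm as the potential is switched off, and its commutator with $F$ stays compact. Each Landau level has index $-1$ (see [1] and [17, Section 7]). Therefore

$$n(2jb)=-j. \tag{4.2}$$

We now localize the index. The matrix below is a bounded variant of the spectral localizer of Loring and Schulz-Baldes [13], and Proposition 4.4 is the counterpart of their index theorem. Let

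$$\rho(x)=\rho_a(x)=\max\{0,\min\{1,\,2-|x-a|/\ell\}\}.$$

Then $\rho=1$ for $|x-a|\le\ell$, and $\rho=0$ for $|x-a|\ge2\ell$. Hence $\rho^4+|F|^2\ge1$.

Let $0\le A\le1$ be an operator such that every $\chi_xA$ is compact. On $\mathcal H\oplus\mathcal H$, define

$$D_a(A)=\begin{pmatrix}\rho(2A-1)\rho&\bar F\\ F&-\rho(2A-1)\rho\end{pmatrix}.$$

We have $D_a(0)^2\ge1$, and $D_a(A)-D_a(0)$ is compact. Put $\varepsilon=1/100$.

**Definition 4.2.** The pair $(a,A)$ is *admissible* if the four operators

$$[A,\rho],\qquad[A,\rho f_1],\qquad[A,\rho f_2],\qquad\rho(A-A^2)\rho$$

all have norm at most $\varepsilon$.

**Lemma 4.3.** *If $(a,A)$ is admissible, then $D_a(A)^2\ge1-16\varepsilon$.*

*Proof.* Put $U=2A-1$ and $K=\rho U\rho$. The diagonal entries of $D_a(A)^2$ equal $K^2+|F|^2$. The off-diagonal entries are $[F,K]$ and its adjoint. Since

$$\rho[f_j,U]\rho=[\rho f_j,U]\rho-[\rho,U]f_j\rho,$$

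we have $\|[F,K]\|\le8\varepsilon$.

Next, $\|K-\rho^2U\|\le2\varepsilon$, so $\|K^2-\rho^2U^2\rho^2\|\le4\varepsilon$. Since $U^2=1-4(A-A^2)$, it follows that $\|K^2-\rho^4\|\le8\varepsilon$. The lemma now follows from $\rho^4+|F|^2\ge1$. $\square$

For an admissible pair, define the *local index* $\nu(a,A)$ to be the spectral flow of the path $s\mapsto D_a(sA)$, $0\le s\le1$. Spectral flow is invariant under norm-continuous homotopies of paths of self-adjoint Fredholm operators whose endpoints remain invertible [15]. Thus:

$$\nu\ \text{ is constant along every norm-continuous path of admissible pairs.} \tag{4.3}$$

**Proposition 4.4.** *Let $P$ be a projection such that every $\chi_xP$ is compact and $T=PFP$ is Fredholm on $P\mathcal H$. Suppose that $[P,\rho]$, $[P,f_1]$ and $[P,f_2]$ have norm at most $\varepsilon/2$. Then $(a,P)$ is admissible and $\nu(a,P)=\operatorname{index}(T)$.*

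*Proof.* Admissibility is clear. Write $P^\perp=1-P$ and $D_s=D_a(sP)$. Let $D'_s$ be obtained from $D_s$ by replacing $F$ with $PFP+P^\perp FP^\perp$, and replacing $\rho(2sP-1)\rho$ with

$$(2s-1)P\rho^2P-P^\perp\rho^2P^\perp .$$

The first replacement changes an entry by at most $\varepsilon$ in norm. Since $\|\rho P\rho-P\rho^2P\|\le\varepsilon$ and $\|[P,\rho^2]\|\le\varepsilon$, the second changes an entry by at most $3\varepsilon$. Hence $\|D_s-D'_s\|\le4\varepsilon$.

The essential spectrum of $D_s$ misses $(-1,1)$. By Lemma 4.3, the spectra of $D_0$ and $D_1$ miss $(-0.91,0.91)$. So the linear homotopy from $D_s$ to $D'_s$ preserves the spectral flow, and $(D'_s)^2\ge3/4$ for $s=0,1$.

On $P^\perp\mathcal H\oplus P^\perp\mathcal H$ the path $D'_s$ is constant. On $P\mathcal H\oplus P\mathcal H$ it is the case $t=0$ of

$$D_{\mu,t}=\begin{pmatrix}\mu B_t&T^*\\T&-\mu B_t\end{pmatrix},\qquad B_t=(1-t)P\rho^2P+t,\qquad\mu=2s-1 .$$

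Since $B_0$ is compact and $T$ is Fredholm, $D_{\mu,t}$ is Fredholm for all $\mu\in[-1,1]$ and $t\in[0,1]$.

For $\mu=\pm1$, the diagonal entries of $D_{\mu,t}^2$ are $B_t^2+T^*T$ and $B_t^2+TT^*$, and they increase with $t$. The off-diagonal entries have norm at most

$$\|[B_0,T]\|=\|PFP^\perp\rho^2P-P\rho^2P^\perp FP\|\le2\varepsilon^2 .$$

Thus $D_{\pm1,t}^2\ge3/4-4\varepsilon^2$ for all $t$, and we may compute the spectral flow at $t=1$.

The operator $D_{\mu,1}$ equals $\mu$ on $\ker T\oplus0$ and equals $-\mu$ on $0\oplus\ker T^*$. On the orthogonal complement of these spaces it is invertible for every $\mu$. So the spectral flow is $\dim\ker T-\dim\ker T^*$. $\square$

## 5. Counting resonances

The last condition in Definition 4.2 says that there are no states near $a$ with energy close to the Fermi energy. In this section we show that it can fail only at a few places.

Fix $\varphi\in C_c^\infty(\mathbf R)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-2,2]$. For $E\in[E_-,E_+]$, put

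$$\theta(\lambda)=\varphi(\tau(\lambda-E)),\qquad r_i=\operatorname{tr}\big(u_i^{1/2}\theta(H)u_i^{1/2}\big),\qquad N=\sum_{|x(i)|\le L}r_i .$$

All the estimates below are uniform in $E$. Define

$$\kappa=(\log\tau)^2\ \text{ in the Landau model},\qquad\kappa=1\ \text{ in the lattice model}.$$

We use the following theorem of Hundertmark, Killip, Nakamura, Stollmann and Veselić [12, Theorem 1]. If two magnetic Schrödinger operators $H,H'$ on $\mathbf R^2$ with bounded potentials differ by a compactly supported potential, then the $m$-th singular value of $e^{-H}-e^{-H'}$ is at most $Ce^{-c\sqrt m}$. The constants are uniform given bounds on the potentials and on the diameter of the support.

**Lemma 5.1.** *Let $i\in\mathcal I$.*

(1) *If $H'$ is obtained from $H$ by changing $\omega_i$ within $[-M,M]$, then $\|\theta(H)-\theta(H')\|_1\le C\kappa$.*

(2) *With the other variables held fixed, $\int_{-M}^Mr_i\,d\omega_i\le C\kappa/\tau$.*

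*Proof.* Put $B=e^{-H}$ in the Landau model and $B=H$ in the lattice model, and define $B'$ similarly. Then

$$B'-B=K_1+K_2,\qquad\operatorname{rank}K_1\le C\kappa,\qquad\|K_2\|_1\le1/\tau, \tag{5.1}$$

with $K_1,K_2$ self-adjoint. In the Landau model this follows from the theorem just quoted. On the lattice we may take $K_2=0$. In both cases $\theta(H)=\Psi(B)$, where $\Psi$ is supported in an interval of length $C/\tau$ and $|\Psi^{(k)}|\le C_k\tau^k$.

(1) For $y=\operatorname{Im}z\ne0$, passing through $B+K_1$ gives

$$\|(B'-z)^{-1}-(B-z)^{-1}\|_1\le\frac{C\kappa}{|y|}+\frac1{\tau y^2}.$$

The function $\Psi$ has an almost analytic extension $\tilde\Psi$, supported in a square of side $C/\tau$, with $|\bar\partial\tilde\Psi|\le C\tau^3y^2$. Now (1) follows from the Helffer–Sjöstrand formula.

(2) Let $H_s$ and $B_s$ be the operators with $\omega_i=s$. The map $s\mapsto B_s-B_0$ is $C^1$ in the trace norm. Its derivative is $u_i$ on the lattice. In the Landau model it is $-\int_0^1e^{-tH_s}u_ie^{-(1-t)H_s}dt$, which converges in the trace norm by (2.2).

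Let $\Theta$ be a primitive of $\Psi$. Then

$$\frac d{ds}\operatorname{tr}\big(\Theta(B_s)-\Theta(B_{-M})\big)=\operatorname{tr}\Big(\Psi(B_s)\frac{dB_s}{ds}\Big).$$

On the lattice the right-hand side is $r_i$. In the Landau model it is $-\operatorname{tr}(u_i^{1/2}\theta(H_s)e^{-H_s}u_i^{1/2})$, which is at most $-cr_i$. Hence

$$\int_{-M}^Mr_i\,d\omega_i\le C\,\big|\operatorname{tr}(\Theta(B_M)-\Theta(B_{-M}))\big| .$$

By Krein's formula, the last trace equals $\int\Psi\xi$, where $\xi$ is the spectral shift function. The spectral shift function is additive. It is bounded pointwise by the rank of the perturbation, and in $L^1$ by its trace norm [19, Chapter 8]. So (5.1) bounds the trace by

$$C\kappa\|\Psi\|_{L^1}+\|\Psi\|_\infty/\tau\le C\kappa/\tau .\qquad\square$$

The next proof adapts the eigenvalue counting argument of Combes, Germinet and Klein [4] to a local trace in infinite volume.

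**Proposition 5.2.** *There are constants $C_2,C_3\ge1$ such that for all $L\ge1$ and all integers $k\ge1$,*

$$\mathbf P(N>C_3k\kappa)\le(C_2L^2/\tau)^k .$$

*Proof.* The operator $\sum_{|x(i)|\le L}u_i$ is bounded uniformly in $L$. By Lemma 5.1(1), a change of one variable changes $N$ by at most $\kappa'=C\kappa$. Let $N^{(i)}$ be the value of $N$ when $\omega_i$ is replaced with $0$. It is independent of $\omega_i$. For $t\ge0$, Lemma 5.1(2) and the boundedness of the density give

$$\begin{aligned}2\kappa'\,\mathbf P(N>t+2\kappa')&\le\sum_{|x(i)|\le L}\mathbf E\big(r_i\,1_{\{N^{(i)}>t+\kappa'\}}\big)\\&\le\frac{C\kappa}\tau\sum_{|x(i)|\le L}\mathbf P(N^{(i)}>t+\kappa')\le\frac{C\kappa L^2}\tau\,\mathbf P(N>t).\end{aligned}$$

Divide by $2\kappa'$ and iterate $k$ times. $\square$

In the Landau model the supports of the $u_i$ need not cover the plane. Unique continuation makes up for this. The choice of a dominant square in the following proof is the device used in [16].

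**Lemma 5.3.** *For all $\omega$, all $E\in[E_-,E_+]$ and all $\phi$ in the domain of $H$,*

$$\|\phi\|^2\le C\Big(\sum_i\|u_i^{1/2}\phi\|^2+\|(H-E)\phi\|^2\Big).$$

*Proof.* On the lattice $\sum_iu_i=1$, so consider the Landau model and put $W=(\sum_iu_i)^{1/2}$. Suppose that the inequality fails. Then there are $H_n$, $E_n$, unit vectors $\phi_n$ and positive numbers $\epsilon_n\to0$ such that $\sum_xe_n(x)\le\epsilon_n$, where

$$e_n(x)=\|\chi_xW\phi_n\|^2+\|\chi_x(H_n-E_n)\phi_n\|^2 .$$

Put $m_n(x)=\|\chi_x\phi_n\|^2$ and $C_0=\sum_ye^{-|y|}$. There is a point $x$ with $m_n(x)>0$ and

$$\sum_ye^{-|x-y|}\big(m_n(y)+e_n(y)/\epsilon_n\big)\le2C_0\,m_n(x),$$

because the sum of the left-hand side over all $x$ is at most $2C_0=2C_0\sum_xm_n(x)$. Move this point to $0$ by a magnetic translation, and rescale $\phi_n$ so that $\|\chi_0\phi_n\|=1$.

Now $\phi_n$ is bounded in $L^2_{\rm loc}$. Both $W\phi_n$ and $(H_b+q_n-E_n)\phi_n$ tend to $0$ in $L^2_{\rm loc}$, where the potentials $q_n$ are uniformly bounded. By interior elliptic estimates, $\phi_n$ is bounded in $H^2_{\rm loc}$. Along a subsequence, $\phi_n\to\phi$ in $H^1_{\rm loc}$, $q_n\to q$ weak-$*$ in $L^\infty$, and $E_n\to E$.

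The limit $\phi\in H^2_{\rm loc}$ solves $(H_b+q-E)\phi=0$. It vanishes on a disc, and yet $\|\chi_0\phi\|=1$. This contradicts unique continuation for the inequality $|\Delta\phi|\le C(|\phi|+|\nabla\phi|)$ on bounded sets. $\square$

**Lemma 5.4.** *There is a constant $C_4$ such that for large $\ell\le\tau$ and all $a\in\mathbf R^2$,*

$$\|\rho_a\theta(H)\rho_a\|\le C_4\Big(\sum_{|x(i)-a|<3\ell}r_i+\ell^{-2}\Big).$$

*Proof.* On the lattice, bound the norm by the trace. In the Landau model, take a smooth $\sigma:\mathbf R^2\to[0,1]$ that equals $1$ on the support of the operator $\rho_a$ and vanishes for $|x-a|\ge5\ell/2$. We may assume that its first and second derivatives are $O(1/\ell)$.

Let $\psi=\theta(H)^{1/2}v$ with $\|v\|=1$. Then $\|(H-E)\psi\|\le C/\tau$, and the magnetic gradient of $\psi$ has norm at most $C$. Hence $\|(H-E)\sigma\psi\|\le C/\ell$. Moreover $\|u_i^{1/2}\sigma\psi\|^2\le r_i$, and $u_i\sigma=0$ unless $|x(i)-a|<3\ell$. Apply Lemma 5.3 to $\sigma\psi$, and note that $\|\rho_a\psi\|\le\|\sigma\psi\|$. $\square$

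## 6. Plateau transition and transport

We now assume that $n(E_-)\ne n(E_+)$.

**Proposition 6.1.** *There are $c,\delta>0$ and $C<\infty$ with the following property. Let $\tau$ be large, let $\tau^{1/8}\le L\le\tau^{1/2}$, and let $k\le10\log\tau$ be a positive integer such that*

$$(C_2L^2/\tau)^k\le\tau^{-3}. \tag{6.1}$$

*Put $R=cL/(k\kappa)$. Then, with probability at least $1-C\tau^{-2}$,*

$$\mathrm{Av}_\tau\Delta_{L,R}(V_t)>\delta^2. \tag{6.2}$$

*In particular, $\Pi(R,\tau)\ge\delta^2/(36L^2)$.*

*Proof.* Choose $\delta$ so that $7\delta\le\varepsilon/2$ and $8C_1\delta\le\varepsilon$. Put

$$m=\lceil2C_3C_4k\kappa/\varepsilon\rceil,\qquad\ell=L/(3m),\qquad R'=\delta\ell/3 .$$

We have $R'\ge R$ if $c$ is small enough, so it suffices to prove (6.2) with $R'$ in place of $R$. For large $\tau$ we have $R'\ge\tau^{1/9}$, $\ell^{-1}\le\delta$ and $C_4\ell^{-2}\le\varepsilon/2$.

Choose points $E_-=E_0<E_1<\dots<E_s=E_+$ with spacing at most $1/\tau$ and $s\le C\tau$. Let $\theta_j$ and $N_j$ be the objects of Section 5 at the energy $E_j$. Write $P_\pm=P_{E_\pm}$, and consider the following conditions.

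(a) $N_j\le C_3k\kappa$ for every $j$.

(b) $\Delta_{L,R'}(P_\pm)\le\delta^2$.

(c) For the switch functions centered at $0$, we have $\|[P_\pm,f_1]\|\le7\delta$ and $\|[P_\pm,f_2]\|\le7\delta$, and $P_\pm FP_\pm$ is Fredholm with index $n(E_\pm)$.

By Proposition 5.2 and (6.1), condition (a) fails with probability at most $C\tau^{-2}$. The same is true of (b), by Definition 2.1 and Markov's inequality, and of (c), by Lemma 4.1. So it suffices to derive a contradiction from (a), (b), (c) and

$$\mathrm{Av}_\tau\Delta_{L,R'}(V_t)\le\delta^2. \tag{6.3}$$

Let $Q=[-L+3\ell,L-3\ell]^2$. For $a\in Q$, the functions $\rho$, $\rho f_1$ and $\rho f_2$ belong to $\mathcal Z(L,\ell)$. For $\zeta\in\mathcal Z(L,\ell)$, it follows from (3.1), (6.3) and the Cauchy–Schwarz inequality that $\mathrm{Av}_\tau\|[V_t,\zeta]\|\le7\delta$. By Proposition 3.2,

$$\|[A_E,\zeta]\|\le\varepsilon\qquad\text{for every }E\in[E_-,E_+]. \tag{6.4}$$

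By (3.1) and (b), we also have $\|[P_\pm,\zeta]\|\le\varepsilon/2$. Hence $(a,P_\pm)$ is admissible for every $a\in Q$. From (4.3), (c) and Proposition 4.4 we conclude that

$$\nu(a,P_\pm)=n(E_\pm)\qquad\text{for every }a\in Q. \tag{6.5}$$

Next we find room for the crossing point. Fix $0\le j<s$. Divide $[-L,L]^2$ into $m$ horizontal strips of height $6\ell$. The interior of one of them contributes at most $N_j/m$ to the sum defining $N_j$. If $a\in Q$ lies on the middle line of that strip, then Lemma 5.4 and (a) give

$$\|\rho_a\theta_j(H)\rho_a\|\le C_4(N_j/m+\ell^{-2})\le\varepsilon. \tag{6.6}$$

In the same way, there is a vertical line on which (6.6) holds. Let $\Gamma_j$ be the intersection of $Q$ with the union of these two lines. It is a connected cross. The horizontal bar of $\Gamma_j$ meets the vertical bar of $\Gamma_{j+1}$.

For $E\in[E_j,E_{j+1}]$ we have $0\le A_E-A_E^2\le\theta_j(H)$. By (6.4) and (6.6), the pair $(a,A_E)$ is admissible for all $(a,E)\in\Gamma_j\times[E_j,E_{j+1}]$. By (4.3), the local index takes a single value $\nu_j$ on this set. Comparing at the energy $E_{j+1}$ and at a point of $\Gamma_j\cap\Gamma_{j+1}$, we find that $\nu_j=\nu_{j+1}$. Thus $\nu_0=\nu_{s-1}$.

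Finally, let $A=(1-t)P_-+tA_{E_-}$, $0\le t\le1$. This is a function of $H$ that takes only the values $0$ and $1$ outside $[E_--1/\tau,\,E_-+1/\tau]$. So $0\le A-A^2\le\theta_0(H)$. The commutator bounds in Definition 4.2 are preserved by convex combinations. Hence $(a,A)$ is admissible for $a\in\Gamma_0$, and (6.5) gives $\nu_0=n(E_-)$. Likewise $\nu_{s-1}=n(E_+)$. This contradicts $n(E_-)\ne n(E_+)$, and proves (6.2).

The last assertion follows from (6.2) and (3.2). $\square$

**Theorem 6.2.** *In either model, let $E_-<E_+$ be insulating energies with $n(E_-)\ne n(E_+)$, and let $\mathcal X$ be a cutoff that equals $1$ near $[E_-,E_+]$. Put $\gamma=3$ in the Landau model and $\gamma=1$ in the lattice model. Then there is $c>0$ such that the following hold for all large $\tau$.*

(1) *We have*

$$\Pi\Big(\frac{c\,\tau^{1/2}}{(\log\tau)^\gamma},\ \tau\Big)\ge\frac c\tau .$$

(2) *For every $p>0$,*

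$$M_p(\tau)\ge c^{\,p+1}\,\frac{\tau^{p/2-1}}{(\log\tau)^{\gamma p}} .$$

*In particular, the transport exponent is at least $1/2$.*

(3) *In the lattice model, $M_2(\tau)\ge c\log\tau$.*

*Proof.* Apply Proposition 6.1 with $L=(\tau/2C_2)^{1/2}$ and $k=\lceil3\log_2\tau\rceil$. Then (6.1) holds and $k\kappa\le C(\log\tau)^\gamma$. This gives (1). Since $M_p(\tau)\ge R^p\,\Pi(R,\tau)$ for every $R$, (2) follows.

In the lattice model $\kappa=1$. For every $L\in[\tau^{1/8},\tau^{1/4}]$, condition (6.1) holds with $k=7$. So there is $c'>0$ such that

$$\Pi(R,\tau)\ge c'R^{-2}\qquad\text{whenever }\ c\tau^{1/8}/7\le R\le c\tau^{1/4}/7,$$

where $c$ is the constant of Proposition 6.1. Substituting this in (2.3) proves (3). $\square$

By (4.2), Theorem 6.2 applies to every band of the Landau model when $M\|\sum_iu_i\|<b$. It also applies when the bands overlap, provided that there are localized energies with different Hall conductances.

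**Remark.** The lower bound is not an effect of rare configurations. The exceptional probabilities in Proposition 6.1 are summable over integer $\tau$. So, with $L$ and $k$ as in the proof of part (1), inequality (6.2) holds almost surely for all large integers $\tau$.

## 7. Transport at a single energy

The delocalized energies in a Landau band are expected to reduce to a single point. Suppose that $E_c$ has insulating energies with different indices arbitrarily close to it on its two sides. Then Theorem 6.2 applies, at all large times, to every cutoff that equals $1$ near $E_c$. Without this assumption we have the following result.

**Theorem 7.1.** *In either model, let $E_-<E_+$ be insulating energies with $n(E_-)\ne n(E_+)$. There is an energy $E_c\in[E_-,E_+]$ such that for every cutoff that equals $1$ near $E_c$, and every $p>0$,*

$$\limsup_{\tau\to\infty}\frac{\log M_p(\tau)}{\log\tau}\ge\frac p2-1 .$$

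*Proof.* Put $R_\tau=\tau^{1/2}(\log\tau)^{-4}$, and write $\Pi_{\mathcal X}$ to show the dependence on the cutoff. It suffices to find $E_c$ such that $\limsup_\tau\tau\,\Pi_{\mathcal X}(R_\tau,\tau)>0$ for every cutoff $\mathcal X$ that equals $1$ near $E_c$.

Suppose that there is no such energy. By compactness, $[E_-,E_+]$ is covered by finitely many open sets $O_j$ carrying cutoffs $\mathcal X_j$, with $\mathcal X_j=1$ on $O_j$ and $\tau\,\Pi_{\mathcal X_j}(R_\tau,\tau)\to0$. Choose cutoffs $\psi_j$ supported in $O_j$ such that $\mathcal X=\sum_j\psi_j$ is a cutoff that equals $1$ near $[E_-,E_+]$. Then

$$e^{-itH}\mathcal X(H)=\sum_j\psi_j(H)\,e^{-itH}\mathcal X_j(H).$$

Let $\chi_{\ge R}=\sum_{|x|\ge R}\chi_x$. By (2.1), we have $\|\chi_{\ge2R}\psi_j(H)(1-\chi_{\ge R})\|\le CR^{-3}$. Together with (2.2), this gives

$$\Pi_{\mathcal X}(2R_\tau,\tau)\le C\sum_j\Pi_{\mathcal X_j}(R_\tau,\tau)+CR_\tau^{-6}=o(1/\tau).$$

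This contradicts Theorem 6.2(1). $\square$

Our argument detects the weight of about one travelling state per box. This accounts for the term $-1$ in the exponent $p/2-1$, and for the logarithm in (1.4). Scaling theory predicts many more such states. We are left with the following question.

**Problem 7.2.** Under the assumptions of Theorem 6.2, is there an $\alpha>0$ such that $M_2(\tau)\ge\tau^\alpha$ for all large $\tau$?

## Data availability

This work does not use or generate any data.

## References

1. Avron, J.E., Seiler, R., Simon, B.: Charge deficiency, charge transport and comparison of dimensions. Comm. Math. Phys. **159** 399–422 (1994)

2. Bellissard, J., van Elst, A., Schulz-Baldes, H.: The noncommutative geometry of the quantum Hall effect. J. Math. Phys. **35** 5373–5451 (1994)

3. Chalker, J.T., Daniell, G.J.: Scaling, diffusion, and the integer quantized Hall effect. Phys. Rev. Lett. **61** 593–596 (1988)

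4. Combes, J.-M., Germinet, F., Klein, A.: Generalized eigenvalue-counting estimates for the Anderson model. J. Stat. Phys. **135** 201–216 (2009)

5. Germinet, F., Klein, A.: Operator kernel estimates for functions of generalized Schrödinger operators. Proc. Amer. Math. Soc. **131** 911–920 (2003)

6. Germinet, F., Klein, A.: A characterization of the Anderson metal-insulator transport transition. Duke Math. J. **124** 309–350 (2004)

7. Germinet, F., Klein, A.: New characterizations of the region of complete localization for random Schrödinger operators. J. Stat. Phys. **122** 73–94 (2006)

8. Germinet, F., Klein, A., Schenker, J.H.: Dynamical delocalization in random Landau Hamiltonians. Ann. of Math. **166** 215–244 (2007)

9. Germinet, F., Klein, A., Schenker, J.H.: Quantization of the Hall conductance and delocalization in ergodic Landau Hamiltonians. Rev. Math. Phys. **21** 1045–1080 (2009)

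10. Halperin, B.I.: Quantized Hall conductance, current-carrying edge states, and the existence of extended states in a two-dimensional disordered potential. Phys. Rev. B **25** 2185–2190 (1982)

11. Huckestein, B.: Scaling theory of the integer quantum Hall effect. Rev. Mod. Phys. **67** 357–396 (1995)

12. Hundertmark, D., Killip, R., Nakamura, S., Stollmann, P., Veselić, I.: Bounds on the spectral shift function and the density of states. Comm. Math. Phys. **262** 489–503 (2006)

13. Loring, T.A., Schulz-Baldes, H.: The spectral localizer for even index pairings. J. Noncommut. Geom. **14** 1–23 (2020)

14. Panati, G., Rojas-Molina, C., Rossi, V.: Dynamical delocalization in disordered 2D Chern insulators. arXiv:2604.27194

15. Phillips, J.: Self-adjoint Fredholm operators and spectral flow. Canad. Math. Bull. **39** 460–467 (1996)

16. Rojas-Molina, C., Veselić, I.: Scale-free unique continuation estimates and applications to random Schrödinger operators. Comm. Math. Phys. **320** 245–274 (2013)

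17. Thiang, G.C., Xia, J.: Fock space: A bridge between Fredholm index and the quantum Hall effect. arXiv:2401.07449

18. Thouless, D.J.: Electrons in disordered systems and the theory of localization. Phys. Rep. **13** 93–142 (1974)

19. Yafaev, D.R.: Mathematical Scattering Theory: General Theory. Transl. Math. Monogr. **105**, Amer. Math. Soc., Providence, 1992
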